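# Agnostic Learning of Shallow Quantum Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of approximating an arbitrary $n$-qubit channel by a constant-depth circuit of unknown architecture. Earlier polynomial-time learners require the channel to be such a circuit, and the known agnostic learners for this class are not computationally efficient. We give an algorithm that, for every fixed depth and accuracy $\epsilon$, runs in polynomial time and outputs a constant-depth circuit with ancillas whose fidelity with the channel is within $\epsilon$ of the best in the class. We also give a fully polynomial algorithm with a constant-factor guarantee, which uses only single-qubit measurements and tolerates adversarially corrupted data. Finally, we show that no dimension-independent guarantee is possible in diamond distance with polynomially many queries.

## 1 Introduction

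Constant-depth circuits are a standard model for near-term quantum devices, and learning them is a basic problem in quantum learning theory. Huang et al. [HLB+24] showed that an unknown constant-depth unitary $U$ can be learned in polynomial time, even if its architecture is unknown. Their algorithm estimates how $U$ acts on each single-qubit Pauli operator and then "sews" these local pieces into a circuit.

This guarantee rests on the promise that the device is such a circuit. Suppose that a device applies the identity with probability $1-\eta$, and otherwise rotates every qubit by a right angle. Locally, each qubit appears rotated by an angle of order $\eta$. The product of these rotations has fidelity $e^{-\Omega(n\eta^2)}$ with the identity, so a small constant misspecification ruins the local approach. This leads to the following question.

> **Question 1 (Agnostic Learning of Shallow Circuits).** Given an arbitrary channel, can we efficiently find a shallow circuit that approximates it almost as well as the best constant-depth unitary?

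We answer this question affirmatively.

### 1.1 Formal Setting and Our Results

For an operator $B$ on $n$ qubits, let $|B\rangle\!\rangle=(B\otimes I)|\mathrm{EPR}\rangle^{\otimes n}$. Let $J(\Phi)$ be the normalized Choi state of a channel $\Phi$. We identify a unitary with its channel.

**Definition 1 (Fidelity).** For channels $\Phi$ and $\Lambda$, let $F(\Phi,\Lambda)=\operatorname{tr}(J(\Phi)J(\Lambda))$.

If one of the channels is unitary, this is the usual entanglement fidelity. In general it is a lower bound on the Uhlmann fidelity of the Choi states, so our guarantees hold for that measure too.

**Definition 2 (Bounded Light Cones).** Input $i$ *influences* output $j$ under $U$ if $[UP_iU^\dagger,Q_j]\ne0$ for some single-qubit Paulis $P,Q$. The class $\mathcal U_k$ consists of the unitaries under which each input influences at most $k$ outputs and each output is influenced by at most $k$ inputs. We write $\mathrm{opt}=\max_{U\in\mathcal U_k}F(\Phi,U)$.

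Every depth-$D$ circuit of two-qubit gates lies in $\mathcal U_{2^D}$, whatever its connectivity. Quantum cellular automata are also covered.

**Definition 3 (Corrupted Samples).** A *sample* from $\Phi$ is obtained by preparing each input qubit in a uniformly random Pauli eigenstate $s_i$, applying $\Phi$, and measuring each output qubit in a uniformly random Pauli basis, with outcome $t_j$. The sample is the list of all $s_i$ and $t_j$. A set of $N$ samples is *$\zeta$-corrupted* if an adversary has inspected them and replaced at most $\zeta N$.

As in [HLB+24], our hypotheses use $n$ ancillas. They are circuits on two $n$-qubit registers. The input is placed in the first register, the second starts maximally mixed, and the first is discarded at the end.

Throughout, $n\ge2$ and $k$ is fixed. Constants in $O(\cdot)$ and degrees of polynomials may depend on $k$. We treat arithmetic, gates and convex programs as exact; precision inverse polynomial in the running time suffices.

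**Our Results.** Our main result makes no assumption on $\Phi$ or on $\mathrm{opt}$.

**Theorem 4 (Main).** *There is a quantum algorithm that, given $0<\epsilon<1$ and queries to an arbitrary $n$-qubit channel $\Phi$, runs in time $n^{\mathrm{poly}(1/\epsilon)}$ and outputs a circuit of depth $O(\epsilon^{-6})$. With probability at least $0.9$, the channel $\Lambda$ of this circuit satisfies*
$$F(\Phi,\Lambda)\ge\mathrm{opt}-\epsilon .$$

If a constant-factor approximation is enough, the running time becomes fully polynomial and samples replace queries.

**Theorem 5.** *There is a classical algorithm that, given a $\zeta$-corrupted set of $N=O((n^2+n/\epsilon)\log n)$ samples from an arbitrary channel $\Phi$, runs in time $\mathrm{poly}(n,1/\epsilon)$ and outputs a circuit of depth $O(1)$. With probability at least $0.9$, its channel $\Lambda$ satisfies*
$$1-F(\Phi,\Lambda)=O(1-\mathrm{opt}+\zeta+\epsilon).$$

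In the realizable case, [HLB+24] learn in the stronger diamond distance $d_\diamond=\frac12\|\cdot\|_\diamond$. This does not carry over, even for products of single-qubit gates.

**Proposition 6.** *Let $\gamma\ge1$. Suppose that for every unitary $\Phi$, an algorithm outputs with probability $2/3$ a channel $\Lambda$ with $d_\diamond(\Lambda,\Phi)\le\gamma\min_{U\in\mathcal U_1}d_\diamond(U,\Phi)+\frac1{10}$. Then it makes at least $\frac19e^{n/(160\gamma^2)}$ queries.*

Thus polynomially many queries force $\gamma=\Omega(\sqrt{n/\log n})$.

**Related Work.** Later work on shallow circuits improves the query complexity [HLS+26] or gives proper learners for a known gate layout [KW26], still in the realizable setting.

Agnostic process tomography was introduced by Wadhwa et al. [WLKD24]. They give efficient algorithms for Pauli, junta and low-degree channels, and treat products of single-qubit gates by reduction to state tomography. For circuits with a bounded number of gates, the class in their work that contains shallow circuits, their algorithm is query-efficient but computationally inefficient. Clifford unitaries can be learned agnostically in quasi-polynomial time [DJJ+26].

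For states, agnostic learners are known for stabilizer states [CGYZ25], product states [BBK+25, BHN26] and matrix product states [BBK+25, CC26]. Arulandu et al. [ADKL25] brought robust statistics to agnostic tomography, obtaining dimension-independent error for product mixed states. None of these classes contains the Choi states of shallow circuits on general architectures. To our knowledge, no polynomial-time algorithm for $\mathcal U_k$ with dimension-independent error was known.

### 1.2 Overview of Algorithmic Techniques

Let $U$ be optimal. We describe $U$ by the vector $\mu$ of Pauli coefficients of the operators $UP_iU^\dagger$. The sewing construction of [HLB+24], which rests on an identity from [ANW11], turns an estimate of $\mu$ into a circuit. We show that the infidelity of this circuit is controlled by the squared *Euclidean* error of the estimate.

To estimate $\mu$, we map each sample to a vector of local statistics (classical shadows [HKP20]) and apply a filter [DKK+16]. Filtering local statistics whose covariance is controlled by a dependency graph is the method of [CDKS18] for Bayesian networks with a known graph. Here the graph is unknown, and the covariance need not be bounded in operator norm. Following [BDLS17], we replace the top eigenvector by a semidefinite program. Ours is designed to be small for every bounded-degree dependency graph at once. This gives Theorem 5. When $\mathrm{opt}$ is small, most samples are outliers, so we let the filter branch, as in list-decodable estimation [CSV17, DKS18].

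The resulting Euclidean error is independent of $n$, but it may be large. We guess the few badly estimated coordinates and sew twice. This gives a circuit close to a unitary $U'$ with $U\approx e^{iH}U'$, where $H$ is an unknown sum of many tiny local terms.

It remains to optimize over $H$. Tiny local terms behave like bosonic modes, as in quantum central limit theorems [GVV89], and $|e^{iH}\rangle\!\rangle$ behaves like a coherent state. We prove a quantitative form of this. It shows that only a bounded number of modes can help the fidelity, and we search over those. Truncating to low weight and then searching a low-dimensional subspace is also the strategy of [BBK+25] for product states.

**Organization.** Section 2 states the facts about local operators that we need. Section 3 gives the algorithms and proves Theorems 4 and 5. Section 4 lists open problems. The remaining proofs are in the appendices.

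## 2 Technical Preliminaries

We write $\|B\|$ for the operator norm and $\|B\|_2^2=\langle\!\langle B|B\rangle\!\rangle$ for the normalized squared Frobenius norm. Pauli strings form an orthonormal basis. Let $\Pi_\omega$ be the projection onto strings of weight at most $\omega$. For a set of qubits $S$, let $\mathbb E_SB$ be the average of $\sigma B\sigma$ over Pauli strings $\sigma$ supported in $S$. This deletes the Pauli terms of $B$ that meet $S$. Define
$$\mathrm{Inf}(B)=\sum_q\ \max_{\sigma\in\{X,Y,Z\}}\|[B,\sigma_q]\|_2^2 .$$
The first lemma is standard; see [MO10].

**Lemma 7.** *For every integer $\omega\ge0$, we have $\|B-\Pi_\omega B\|_2^2\le\mathrm{Inf}(B)/(\omega+1)$. In particular, a unitary $B$ satisfies $1-|\langle\!\langle I|B\rangle\!\rangle|^2\le\mathrm{Inf}(B)$.*

An *$s$-local family* is a list of Hermitian operators $h_j$, each supported on at most $s$ qubits. Its *load* at qubit $q$ is $\ell(q)=\sum_{j:\,q\in\operatorname{supp}h_j}\|h_j\|$, and $\ell(S)=\sum_{q\in S}\ell(q)$. The family is *$(L,\delta)$-bounded* if $\sum_q\ell(q)^2\le L$ and $\max_q\ell(q)\le\delta$. With $H=\sum_jh_j$, an *exponential* of the family is either $e^{iH}$ or a product $\prod_je^{ih_j}$ in any order.

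**Lemma 8.** *Let $V$ be an exponential of an $(L,\delta)$-bounded $s$-local family. Let $B$ be supported on $S$, with $\|B\|\le1$.*

1. *$\|VBV^\dagger-B\|\le2\ell(S)$, and $\mathrm{Inf}(V)\le4L$.*
2. *$\|VBV^\dagger-B-i[H,B]\|\le(4|S|+4s+2)\,\delta\,\ell(S)$.*
3. *Let $V'$ be an exponential of another such family whose sum differs from $H$ by a multiple of $I$. Then $1-|\langle\!\langle V|V'\rangle\!\rangle|^2=O(s^2\delta^2L)$.*

A *table* $A$ consists of Hermitian operators $A_{i,P}$ for $i\in[n]$ and $P\in\{X,Y,Z\}$. It is *$\kappa$-local* if, for each $i$, the three operators are supported on a set $S_i$ of size at most $\kappa$, and each qubit lies in at most $\kappa$ of these sets. The table of $U$ is $A^U_{i,P}=UP_iU^\dagger$. Two tables are *$(L,\delta)$-close* if the numbers $d_i=\max_P\|A_{i,P}-A'_{i,P}\|$ satisfy $\sum_id_i^2\le L$ and $\max_id_i\le\delta$.

For a $\kappa$-local table $A$, define unitary gates on two $n$-qubit registers by
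$$\hat W_i=\operatorname{sign}\Big(\tfrac12\big(I+\textstyle\sum_PP_i\otimes A_{i,P}\big)\Big),\qquad \operatorname{sign}(0)=1 .$$
Greedy coloring arranges these gates in a constant number of layers. Let $\hat W$ be the resulting circuit and $\mathrm{Sew}(A)$ its channel. Let $\mathrm{Sew}^{\leftarrow}(A)$ be the channel of the same circuit with the roles of the two registers exchanged.

**Lemma 9 (Sewing).** *Let $U\in\mathcal U_\kappa$, and let $A$ be $\kappa$-local and $(L,\delta)$-close to $A^U$. With constants depending only on $\kappa$:*

1. *$1-F(U,\mathrm{Sew}(A))=O(L)$ and $1-F(U^\dagger,\mathrm{Sew}^\leftarrow(A))=O(L)$.*
2. *The table $A'_{i,P}=\mathrm{Sew}(A)(P_i)$ is $O(1)$-local. There is a product exponential $C$ of an $O(1)$-local, $(O(L),O(\delta))$-bounded family such that $CU\in\mathcal U_{O(1)}$ and $A'$ is $(O(\delta^2L),O(\delta^2))$-close to $A^{CU}$.*

Part 2 says that sewing an inconsistent table produces a much more consistent one, at the price of changing the unitary that it describes.

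## 3 Agnostic Learning Algorithm

### 3.1 Main Technical Propositions and Proofs of Theorems 4 and 5

A *site* is one of the $n$ inputs or $n$ outputs. Let $\mathcal E$ be the set of triples $e=(i,P,Q)$, where $i\in[n]$, $P\in\{X,Y,Z\}$, and $Q$ is a Pauli string of weight between $1$ and $k$. The triple *touches* input $i$ and the outputs in $\operatorname{supp}Q$. We write $e\ni u$ if $e$ touches site $u$.

A vector $\nu\in\mathbb R^{\mathcal E}$ has *degree* at most $D$ if each site is touched by at most $D$ of its nonzero coordinates. It defines the table $A^\nu_{i,P}=\sum_Q\nu_{i,P,Q}Q$.

Fix an optimal $U\in\mathcal U_k$, and let $\mu$ be the vector with $A^\mu=A^U$. Its entries lie in $[-1,1]$, and its degree is at most $\Delta=3k4^k$. If $\nu$ has degree at most $3\Delta$, then $\nu-\mu$ has at most $4\Delta$ nonzero coordinates for each input. Hence
$$A^\nu\text{ is $O(1)$-local and }\big(O(\|\nu-\mu\|_2^2),\,O(\|\nu-\mu\|_\infty)\big)\text{-close to }A^U.\tag{1}$$

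**Proposition 10 (Filtering).** *Given $N=O((n^2+n/\epsilon)\log n)$ samples, each of the following holds with probability at least $0.99$.*

1. *In time $n^{\mathrm{poly}(1/\epsilon)}$ we can list vectors of degree at most $2\Delta$. If $\mathrm{opt}\ge\epsilon$ and the samples are uncorrupted, one of them satisfies $\|\nu-\mu\|_2^2=O(\epsilon^{-4})$.*
2. *Let the samples be $\zeta$-corrupted, and put $\eta'=3(1-\mathrm{opt})+\zeta+\epsilon$. In time $\mathrm{poly}(n,1/\epsilon)$ we can compute one vector of degree at most $2\Delta$. If $\eta'\le0.1$, it satisfies $\|\nu-\mu\|_2^2=O(\eta')$.*

Now let $h$ be a real vector indexed by the Pauli strings of weight between $1$ and $s$. Put $H_h=\sum_Ph_PP$ and $\ell_h(q)=\sum_{P:\,q\in\operatorname{supp}P}|h_P|$. Let $\mathcal K$ be the convex set of those $h$ for which the family $(h_PP)_P$ is $(L,\delta)$-bounded.

**Proposition 11 (Local Search).** *Fix $s$. Let $L\ge1$, $0<\xi<1$ and $\delta\le\xi/L$. Given copies of any $2n$-qubit state $\rho$, in time $n^{\mathrm{poly}(L/\xi)}$ we can list $n$-qubit unitary circuits of depth $O(L/\xi^2)$. With probability at least $0.99$, for every $h^*\in\mathcal K$ the list contains a circuit $V$ with*
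$$\langle\!\langle V|\rho|V\rangle\!\rangle\ge\langle\!\langle e^{iH_{h^*}}|\rho|e^{iH_{h^*}}\rangle\!\rangle-O(\xi).$$

**Proof of Theorem 5.** The claim is trivial if $\eta'>0.1$. Otherwise take $\nu$ from Proposition 10(2) and output $\Lambda=\mathrm{Sew}(A^\nu)$. By (1) and Lemma 9(1), $1-F(U,\Lambda)=O(\eta')$.

To pass from $U$ to $\Phi$, let $\rho_1=J(\Phi)$, $\rho_2=J(\Lambda)$, $\psi=|U\rangle\!\rangle$ and $a_j=1-\langle\psi|\rho_j|\psi\rangle$. The operators $B_j=I-\sqrt{\rho_j}$ satisfy $0\preceq B_j^2\preceq B_j\preceq I-\rho_j$. Therefore
$$\sqrt{\operatorname{tr}(\rho_1\rho_2)}\ge|\langle\psi|(I-B_1)(I-B_2)|\psi\rangle|\ge1-a_1-a_2-\sqrt{a_1a_2}.$$
It follows that $1-F(\Phi,\Lambda)\le3(a_1+a_2)=O(\eta')$. ∎

**Proof of Theorem 4.** We may assume $\mathrm{opt}\ge\epsilon$. Let $\xi=c\epsilon$ for a small constant $c$. The algorithm explores all of the choices below, and we follow the correct ones.

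*Step 1: a coarse estimate.* Choose $\nu$ from the list in Proposition 10(1) with $\|\nu-\mu\|_2^2\le L_0$, where $1\le L_0=O(\epsilon^{-4})$.

*Step 2: removing large errors.* Let $\delta_0=c'\xi/L_0$ for a small constant $c'$. At most $L_0/\delta_0^2$ coordinates have error above $\delta_0$. Guess them, and replace each by the value of $\mu$ rounded toward zero to a multiple of $\delta_0$. There are $n^{\mathrm{poly}(1/\epsilon)}$ guesses, and we discard those of degree above $3\Delta$. For the correct guess, (1) shows that $A=A^\nu$ is $(O(L_0),O(\delta_0))$-close to $A^U$.

*Step 3: sewing twice.* Compute the table $A'$ of Lemma 9(2) by simulating light cones. Let $U'=CU$ be the unitary given by that lemma. Put $\Lambda_0=\mathrm{Sew}(A')$ and $\Lambda_0^\leftarrow=\mathrm{Sew}^\leftarrow(A')$. Apply Lemma 9(1) to $U'$ and $A'$. It shows that these channels have infidelity $O(\delta_0^2L_0)=O(\xi^2)$ with $U'$ and $U'^\dagger$, respectively. So their Choi states are within trace distance $O(\xi)$ of $J(U')$ and $J(U'^\dagger)$.

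*Step 4: local search.* The unitary $C^\dagger$ is an exponential of an $s$-local, $(O(L_0),O(\delta_0))$-bounded family, with $s=O(1)$. Let $h^*$ be the vector of non-identity Pauli coefficients of the sum of this family. Passing to Pauli coefficients multiplies loads by at most $4^s$. So $h^*\in\mathcal K$ for some $L=\Theta(L_0)$ and $\delta=O(\delta_0)$, and $\delta\le\xi/L$ when $c'$ is small enough. By Lemma 8(3), the states $|C^\dagger\rangle\!\rangle$ and $|e^{iH_{h^*}}\rangle\!\rangle$ are within trace distance $O(\xi)$.

Apply Proposition 11 to $\rho=J(\Phi\circ\Lambda_0^\leftarrow)$, which costs one query per copy. By data processing, $\rho$ is within trace distance $O(\xi)$ of $J(\Phi\circ U'^\dagger)$. Hence every unitary $V$ satisfies
$$\langle\!\langle V|\rho|V\rangle\!\rangle=F(\Phi,VU')\pm O(\xi).$$
Since $C^\dagger U'=U$, some listed $V$ has $F(\Phi,VU')\ge\mathrm{opt}-O(\xi)$. By Step 3, the candidate $\Lambda=V\circ\Lambda_0$ has $F(\Phi,\Lambda)\ge\mathrm{opt}-O(\xi)$. Its depth is $O(L/\xi^2)=O(\epsilon^{-6})$.

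*Step 5: selection.* There are $n^{\mathrm{poly}(1/\epsilon)}$ candidates. Use swap tests to estimate $F(\Phi,\Lambda)$ for all of them to within $\xi$, with overall success probability $0.99$. Output the best one. For small enough $c$, the total loss is at most $\epsilon$. ∎

### 3.2 Algorithm `Branching-Filter`

**Setup and Structural Lemmas.** Map a sample $z=(s,t)$ to the vector $\chi_z\in\mathbb R^{\mathcal E}$ with
$$\chi_z(i,P,Q)=3\langle s_i|P|s_i\rangle\prod_{j\in\operatorname{supp}Q}3\langle t_j|Q_j|t_j\rangle .$$
For a uniformly random Pauli eigenstate $s$, we have $\mathbb E\big[3\langle s|P|s\rangle\,|s\rangle\langle s|\big]=P/2$. It follows that $\chi_z$ has mean $\mu$ when $z$ is a sample from $U$.

Define the norm
$$\|c\|_*^2=\sum_u\Big(\sum_{e\ni u}|c_e|\Big)^2,$$
where $u$ ranges over sites. Let $\mathcal M$ be the set of positive semidefinite matrices $M$, indexed by $\mathcal E$, for which there are numbers $\tau_u\ge0$ with
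$$\sum_u\tau_u\le1,\qquad\sum_{e\ni u,\ e'\ni v}|M_{ee'}|\le\frac{\tau_u+\tau_v}2\quad\text{for all sites }u,v .$$
We can optimize over $\mathcal M$ by semidefinite programming. It contains $cc^{\mathsf T}$ whenever $\|c\|_*\le1$; take $\tau_u=(\sum_{e\ni u}|c_e|)^2$. Write $\|x\|_M^2=x^{\mathsf T}Mx$.

**Lemma 12.** *There is a constant $b\ge1$ such that, with probability at least $0.99$, the $N$ uncorrupted samples contain a subset $G$ satisfying*
$$\frac1N\sum_{z\in G}\|\chi_z-\mu\|_M^2\le b^2\quad\text{for all }M\in\mathcal M\tag{2}$$
*and the following, where $\eta=1-\mathrm{opt}$.*

1. *If $\mathrm{opt}\ge\epsilon$, then $|G|\ge\epsilon N/4$.*
2. *$|G|\ge(1-3\eta-\epsilon)N$, and $\big|\frac1N\sum_{z\in G}\langle c,\chi_z-\mu\rangle\big|=O(\sqrt{\eta+\epsilon})$ whenever $\|c\|_*\le1$.*

The filter keeps weights $w_z\in[0,1]$. The weight of a set $S$ of samples is $w(S)=\frac1N\sum_{z\in S}w_z$, and $\mu_w$ is the weighted mean of the $\chi_z$.

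> **Algorithm 1** `Branching-Filter`$(\alpha)$
>
> Set $r=8b/\alpha$, $\lambda=40r^2/\alpha$, and $w_z=1$ for all $z$. Repeat the following, abandoning any branch on which $w=0$.
>
> 1. Find $M\in\mathcal M$ maximizing $\frac1N\sum_zw_z\|\chi_z-\mu_w\|_M^2$. If the maximum is at most $\lambda$, output $w$ and stop this branch.
> 2. For each sample $y$, let $\mathrm{Far}(y)=\{z:\|\chi_z-\chi_y\|_M>r\}$.
> 3. If some $y$ has $w(\mathrm{Far}(y))\le\alpha/4$, let $f_z=\|\chi_z-\chi_y\|_M^2$. Multiply each positive weight $w_z$ by $1-f_z/f_{\max}$, where $f_{\max}$ is the largest $f_z$ among samples of positive weight.
> 4. Otherwise, branch over all samples $y$, and set the weights in $\mathrm{Far}(y)$ to zero.

**Lemma 13.** *Suppose that the input contains a set $G$ that satisfies (2) and has $|G|\ge\alpha N$. Then some output has $w(G)\ge\alpha/2$. If $\alpha=0.9$, the algorithm never branches, and it removes no more weight from $G$ than from the complement of $G$.*

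The vector $\mu_w$ may be dense. The next lemma restores bounded degree.

**Lemma 14.** *Given $\nu$, we can compute in polynomial time a vector $\hat\nu$ of degree at most $2\Delta$ with the following property. If $|\langle c,\nu-\mu\rangle|\le\beta\|c\|_*$ for all $c$, then $\|\hat\nu-\mu\|_2=O(\beta)$.*

By Lemma 14, it suffices to bound $\bar\phi=\langle c,\mu_w-\mu\rangle$ for every $c$ with $\|c\|_*\le1$. Write $\phi_z=\langle c,\chi_z-\mu\rangle$. The stopping rule gives
$$\frac1N\sum_zw_z(\phi_z-\bar\phi)^2\le\lambda .$$

**The Case of Low Fidelity.** Take $\alpha=\epsilon/4$. For the output given by Lemma 13,
$$\frac\alpha2\,\bar\phi^2\le\frac1N\sum_{z\in G}w_z\big(2\phi_z^2+2(\phi_z-\bar\phi)^2\big)\le2b^2+2\lambda .$$
Since $\lambda=O(\alpha^{-3})$, we get $\bar\phi^2=O(\epsilon^{-4})$. This proves Proposition 10(1).

**The Case of High Fidelity.** Take $\alpha=0.9$, and output $\nu=0$ if the algorithm ever tries to branch. Assume $\eta'\le0.1$. Let $G'$ consist of the members of $G$ that were not replaced, and let $B$ be the rest of the input. Then $G'$ satisfies (2) and $|B|\le\eta'N$, so Lemma 13 applies to $G'$.

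Give the replaced members of $G$ weight zero. Then $\frac1N\sum_{z\in G}(1-w_z)\le2\eta'$, and
$$w(G'\cup B)\,\bar\phi=\frac1N\sum_{z\in G}\phi_z-\frac1N\sum_{z\in G}(1-w_z)\phi_z+\frac1N\sum_{z\in B}w_z\phi_z .$$
By Lemma 12(2) and Cauchy–Schwarz, the three terms have absolute value at most $O(\sqrt{\eta'})$, $b\sqrt{2\eta'}$ and $\sqrt{\eta'\lambda}+\eta'|\bar\phi|$, respectively. Since $w(G'\cup B)\ge0.8$, we get $|\bar\phi|=O(\sqrt{\eta'})$. This proves Proposition 10(2).

**Running Time.** Every iteration sets some positive weight to zero, so a branch has at most $N$ iterations. Step 4 removes weight more than $\alpha/4$, so it occurs fewer than $4/\alpha$ times on a branch. There are therefore at most $N^{4/\alpha}$ branches.

### 3.3 Algorithm `Local-Search`

**Setup and Structural Lemmas.** We identify an operator $B$ with the vector $|B\rangle\!\rangle$. For a Pauli string $P$, define the linear map
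$$a_P(B)=P\cdot\mathbb E_{\operatorname{supp}P}B .$$
It sends a Pauli string $T$ to $PT$ if their supports are disjoint, and to $0$ otherwise. It plays the role of a creation operator. Put $a_g=\sum_Pg_Pa_P$.

**Lemma 15.** *Let $L\ge1$ and $h\in\mathcal K$, and let $g$ be a difference of two points of $\mathcal K$. Put $V=e^{iH_h}$. Then*
$$\Big\|\frac{d}{dt}e^{iH_{h+tg}}\Big|_{t=0}-i\,a_gV+\langle g,h\rangle V\Big\|_2=O(\delta L),$$
*and for every $\omega\ge1$,*
$$\|a_gV-\Pi_\omega a_gV\|_2=O\big(\delta L+L^{3/2}/\sqrt\omega\big).$$

Set $\omega=\lceil L^3/\xi^2\rceil$, $m=(\omega+1)^s$, $\theta=\xi^2/L$ and $\beta=\xi/\sqrt m$. Define the real positive semidefinite matrix
$$\Gamma_{PQ}=\operatorname{Re}\operatorname{tr}\big(a_P^\dagger\,\Pi_\omega\rho\,\Pi_\omega\,a_Q\big).$$
For every unitary $V$ and real vector $g$,
$$\big\|\sqrt\rho\,\Pi_\omega a_g|V\rangle\!\rangle\big\|^2\le g^{\mathsf T}\Gamma g.\tag{3}$$
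The map $a_Pa_P^\dagger$ projects onto the strings that agree with $P$ on $\operatorname{supp}P$. A string of weight at most $\omega$ agrees in this way with at most $m$ strings $P$. Hence $\operatorname{tr}\Gamma\le m$.

Each entry of $\Gamma$ is a sum of $n^{O(\omega)}$ numbers $\operatorname{Re}\langle\!\langle T|\rho|T'\rangle\!\rangle$, where $T,T'$ are Pauli strings. These can be estimated from the overlaps of $\rho$ with $|T\rangle\!\rangle$ and $(|T\rangle\!\rangle\pm|T'\rangle\!\rangle)/\sqrt2$. In the Bell basis, these states are superpositions of at most two basis states, so they are easy to prepare.

> **Algorithm 2** `Local-Search`
>
> 1. Compute a symmetric estimate $\hat\Gamma$ with $\|\hat\Gamma-\Gamma\|\le\theta$.
> 2. Let $\mathcal V$ be the span of the eigenvectors of $\hat\Gamma$ with eigenvalue above $2\theta$. Abort if $\dim\mathcal V>m/\theta$.
> 3. For each point $x$ in a $\beta$-net of the ball of radius $\sqrt L$ in $\mathcal V$, do the following.
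>     - Find $\tilde h\in\mathcal K$ of least Euclidean norm with $\|\mathrm{Proj}_{\mathcal V}\tilde h-x\|_2\le\beta$, if there is one.
>     - Let $D=\lceil L/\xi^2\rceil$. Obtain $h^\circ$ from $\tilde h$ by zeroing each coordinate with $|\tilde h_P|<\ell_{\tilde h}(q)/D$ for some $q\in\operatorname{supp}P$.
>     - Output $\prod_Pe^{ih_P^\circ P}$, arranged in layers by greedy coloring.

**Proof of Proposition 11.** Step 1 succeeds with probability $0.99$ in time $n^{\mathrm{poly}(L/\xi)}$. In that case Step 2 does not abort, because $\Gamma$ has at most $m/\theta$ eigenvalues above $\theta$. The net has size $\exp(\mathrm{poly}(L/\xi))$.

Fix $h^*\in\mathcal K$. Since $\|h^*\|_2^2\le\sum_q\ell_{h^*}(q)^2\le L$, some net point $x$ is within $\beta$ of $\mathrm{Proj}_{\mathcal V}h^*$. The corresponding $\tilde h$ has $\|\tilde h\|_2\le\|h^*\|_2$. The difference $g=h^*-\tilde h$ satisfies $\|\mathrm{Proj}_{\mathcal V}g\|_2\le2\beta$ and $\|g\|_2^2\le4L$. Therefore
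$$g^{\mathsf T}\Gamma g\le(m+\theta)\,4\beta^2+3\theta\|g\|_2^2=O(\xi^2).$$

For $t\in[0,1]$, let $h_t=\tilde h+tg\in\mathcal K$ and $v(t)=\sqrt\rho\,|e^{iH_{h_t}}\rangle\!\rangle$. By Lemma 15, (3) and our choice of parameters,
$$v'(t)=-\langle g,h_t\rangle\,v(t)+\mathrm{err}(t),\qquad\|\mathrm{err}(t)\|=O(\xi).$$
Since $\langle g,h_t\rangle$ is the derivative of $\|h_t\|_2^2/2$, integration gives
$$v(1)=e^{(\|\tilde h\|_2^2-\|h^*\|_2^2)/2}\,v(0)+\int_0^1e^{(\|h_t\|_2^2-\|h^*\|_2^2)/2}\,\mathrm{err}(t)\,dt .$$
By convexity of the norm, $\|h_t\|_2\le\|h^*\|_2$ for all $t$. Hence $\|v(1)\|\le\|v(0)\|+O(\xi)$. That is, the overlap of $e^{iH_{\tilde h}}$ with $\rho$ is at least that of $e^{iH_{h^*}}$, minus $O(\xi)$.

It remains to analyze the rounding. We have
$$\|\tilde h-h^\circ\|_2^2\le\sum_q\ell_{\tilde h}(q)^2/D\le\xi^2,$$
so Duhamel's formula gives $\|e^{iH_{\tilde h}}-e^{iH_{h^\circ}}\|_2\le\xi$. By Lemma 8(3), replacing $e^{iH_{h^\circ}}$ with the product changes the overlap by $O(\delta\sqrt L)=O(\xi)$. Each qubit lies in at most $D$ nonzero terms of $h^\circ$, so the product has depth $O(D)$. ∎

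## 4 Conclusions and Future Directions

We have shown that constant-depth unitaries on arbitrary architectures can be learned agnostically in polynomial time at any fixed accuracy, and within a constant factor in fully polynomial time.

Our learners are improper: they use ancillas and greater depth than the circuits they compete with. It is open whether the exponent of $n$ in Theorem 4 can be made independent of $\epsilon$, and whether the factor in Theorem 5 can be made independent of $k$. It would also be interesting to compete with noisy shallow circuits, whose Choi states are mixed.

## A Omitted Proofs from Section 2

**Proof of Lemma 7.** Write $B=\sum_T\hat B(T)\,T$, and let $|T|$ be the weight of $T$. Then
$$\sum_T|T|\,|\hat B(T)|^2=\sum_q\|B-\mathbb E_qB\|_2^2\le\mathrm{Inf}(B),$$
because $B-\mathbb E_qB$ is an average of the operators $[B,\sigma_q]\sigma_q$. Both claims follow. ∎

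**Proof of Lemma 8.** We have $e^{iH}=\lim_{r\to\infty}(\prod_je^{ih_j/r})^r$. Each product on the right is an exponential of a family with the same sum and the same loads. So it suffices to prove parts 1 and 2 for $V=e^{ih_1}e^{ih_2}\cdots$.

Let $V_{<j}$ be the product of the first $j-1$ factors, and let $D_j=e^{ih_j}Be^{-ih_j}-B$. Then
$$VBV^\dagger-B=\sum_jV_{<j}D_jV_{<j}^\dagger .$$
We have $\|D_j\|\le2\|h_j\|$, and $D_j=0$ unless $\operatorname{supp}h_j$ meets $S$. This proves the first bound in part 1. Taking $B=\sigma_q$ gives $\|[V,\sigma_q]\|\le2\ell(q)$, and hence $\mathrm{Inf}(V)\le4L$.

Each $D_j$ is supported on at most $|S|+s$ qubits. Applying part 1 to $D_j$ gives
$$\|V_{<j}D_jV_{<j}^\dagger-D_j\|\le4(|S|+s)\,\delta\,\|h_j\| .$$
Also $\|D_j-i[h_j,B]\|\le2\|h_j\|^2\le2\delta\|h_j\|$. Summing over the terms that meet $S$ proves part 2.

For part 3, let $\ell'$ be the load of the second family. By part 2,
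$$\|[V^\dagger V',\sigma_q]\|=\|V'\sigma_qV'^\dagger-V\sigma_qV^\dagger\|=O\big(s\delta(\ell(q)+\ell'(q))\big).$$
Now apply Lemma 7 to $V^\dagger V'$. ∎

**Proof of Lemma 9.** Let
$$W_i=\tfrac12\Big(I+\sum_PP_i\otimes UP_iU^\dagger\Big)=(I\otimes U)\,\mathrm{SWAP}_i\,(I\otimes U^\dagger).$$
These are commuting Hermitian unitaries. Their product $W$ satisfies
$$W(B\otimes I)W^\dagger=I\otimes UBU^\dagger,\qquad W(I\otimes B)W^\dagger=U^\dagger BU\otimes I .$$
So $W$ implements $U$ in one direction and $U^\dagger$ in the other.

Let $d_i$ be the distances between $A$ and $A^U$. The operator inside the sign defining $\hat W_i$ is within $3d_i/2$ of $W_i$. Its eigenvalues are therefore within $3d_i/2$ of $\pm1$, which gives $\|\hat W_i-W_i\|\le3d_i$.

Number the gates so that $\hat W=\hat W_1\cdots\hat W_n$. Put $W_{<i}=W_1\cdots W_{i-1}$ and $E_i=W_{<i}\hat W_iW_iW_{<i}$. By induction,
$$\hat W=EW,\qquad E=E_1\cdots E_n .$$
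Since the $W_j$ commute, those that do not meet the support of $\hat W_iW_i$ cancel in $E_i$. So each $E_i$ acts on $O(1)$ qubits, and each qubit lies in the support of $O(1)$ of them. Write $E_i=e^{ih_i}$ with $\|h_i\|\le\frac\pi2\|E_i-I\|\le5d_i$. The family $(h_i)$ is $O(1)$-local and $(O(L),O(\delta))$-bounded. Let $H$ be its sum and $\ell$ its load.

*Part 1.* Lemmas 7 and 8(1) give $1-|\langle\!\langle W|\hat W\rangle\!\rangle|^2=O(L)$. The states $J(U)$ and $J(\mathrm{Sew}(A))$ are obtained from $|W\rangle\!\rangle$ and $|\hat W\rangle\!\rangle$ by the same partial trace. The first claim follows from monotonicity of fidelity, since $J(U)$ is pure. The other direction is identical.

*Part 2.* The table $A'$ is $O(1)$-local because $\hat W$ has constant depth. Let $\mathbb E_1$ be the normalized partial trace over the first register, and let $S_i$ be the set of outputs influenced by input $i$. By Lemma 8(2),
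$$A'_{i,P}=\mathbb E_1\big[E\,(I\otimes A^U_{i,P})\,E^\dagger\big]=A^U_{i,P}+i\,[\mathbb E_1H,A^U_{i,P}]+O(\delta\,\ell(S_i)),$$
where the error is in operator norm.

The family $(\mathbb E_1h_j)_j$ has no larger supports or loads than $(h_j)_j$. Let $C=\prod_je^{i\mathbb E_1h_j}$, ordered in $O(1)$ layers of disjoint gates. Then $CU\in\mathcal U_{O(1)}$. By Lemma 8(2), the operator $A^{CU}_{i,P}=CA^U_{i,P}C^\dagger$ has the same expansion as $A'_{i,P}$. So the two differ by $O(\delta\,\ell(S_i))$. Finally, $\ell(S_i)=O(\delta)$ and $\sum_i\ell(S_i)^2=O(L)$. ∎

## B Omitted Proofs from Section 3

**Proof of Lemma 12.** Let $p$ and $p'$ be the laws of a sample from $U$ and from $\Phi$. They arise from the same product measurement on the $2n$ sites of $J(U)$ and $J(\Phi)$.

*Covariance under $p$.* Define the *cone* of input $i$ to be $\{i\}$, and the cone of an output to be the set of inputs that influence it. The probability of given outcomes on a set of sites has the form
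$$2^{-n}\operatorname{tr}\big(U^\dagger B_{\rm out}U\,B_{\rm in}^{\mathsf T}\big),$$
and the operator in the trace is supported on the union of the cones of those sites. Hence two sets of sites with disjoint cones have independent outcomes under $p$.

Write $u\sim v$ if the cones of $u$ and $v$ meet. Each site is related to at most $k(k+1)$ sites. Let $\Sigma$ be the covariance matrix of $\chi_z$ under $p$. Its entries are at most $9^{k+1}$ in absolute value, and $\Sigma_{ee'}=0$ unless $e\ni u$ and $e'\ni v$ for some $u\sim v$. So for all $M\in\mathcal M$,
$$\langle M,\Sigma\rangle\le9^{k+1}\sum_{u\sim v}\frac{\tau_u+\tau_v}2\le9^{k+1}k(k+1)=:b_0^2 .$$

*The set $G$.* Let $\bar p=\min(p',4p)$. Put each sample $z$ in $G$ independently with probability $\bar p(z)/p'(z)$. Monotonicity of fidelity gives $\sum_z\sqrt{p(z)p'(z)}\ge\sqrt{\mathrm{opt}}$. This has two consequences.

First, by Cauchy–Schwarz,
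$$\mathrm{opt}\le\sum\min(p,p')\cdot\sum\max(p,p')\le2\sum\bar p .$$

Second, $\sum(\sqrt p-\sqrt{p'})^2\le2\eta$. Where $p'>4p$, we have $p'-4p\le\frac43(\sqrt{p'}-\sqrt p)^2$. Therefore $\sum\bar p\ge1-\frac83\eta$.

Chernoff bounds now give both estimates on $|G|$.

*Moments on $G$.* Since $\bar p\le4p$, the matrix $\frac1N\sum_{z\in G}(\chi_z-\mu)(\chi_z-\mu)^{\mathsf T}$ has expectation $\preceq4\Sigma$. By Hoeffding's inequality and a union bound, all of its $n^{O(1)}$ entries are within $1/(2n)$ of their expectations. Every $M\in\mathcal M$ has $\sum_{e,e'}|M_{ee'}|\le2n$. So (2) holds with $b^2=4b_0^2+1$.

Now let $\|c\|_*\le1$ and $\phi_z=\langle c,\chi_z-\mu\rangle$. We have $\sum p\,\phi=0$ and $\sum p\,\phi^2\le b_0^2$. The function $\bar p$ lies between $p$ and $p'$ and is at most $4p$, so $(\bar p-p)^2\le9p\,(\sqrt{p'}-\sqrt p)^2$. By Cauchy–Schwarz,
$$\Big|\sum\bar p\,\phi\Big|=\Big|\sum(\bar p-p)\phi\Big|\le3b_0\sqrt{2\eta}.$$
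By Hoeffding's inequality again, every entry of $\frac1N\sum_{z\in G}(\chi_z-\mu)$ is within $\sqrt{\epsilon/n}$ of its expectation. Since $\|c\|_1\le\sqrt{2n}\,\|c\|_*$, the last claim follows. ∎

**Proof of Lemma 13.** We construct a branch on which $w(G)\ge\alpha/2$ always holds. Assume that it holds at the start of an iteration.

*Step 3.* The complement of $\mathrm{Far}(y)$ contains weight at least $\alpha/4$ from $G$. By (2), it contains some $z$ with $\|\chi_z-\mu\|_M\le2b/\sqrt\alpha\le r$. Thus $\|\chi_y-\mu\|_M\le2r$, and
$$\frac1N\sum_{z\in G}w_zf_z\le2b^2+8r^2\le10r^2 .$$
On the other hand, $\frac1N\sum_zw_zf_z>\lambda$, because the weighted mean minimizes the weighted sum of squared distances. So at most a fraction $10r^2/\lambda=\alpha/4$ of the weight removed in this step comes from $G$. All executions of Step 3 together therefore remove at most $\alpha/4$ from $G$.

*Step 4.* By (2), some $y\in G$ has $\|\chi_y-\mu\|_M\le b/\sqrt\alpha\le r/2$. We follow that branch. Every $z\in\mathrm{Far}(y)$ has $\|\chi_z-\mu\|_M>r/2$, so (2) gives
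$$w(G\cap\mathrm{Far}(y))\le4b^2/r^2=\alpha^2/16 .$$
There are fewer than $4/\alpha$ such steps, so together they remove at most $\alpha/4$ from $G$. This proves the invariant.

If $\alpha=0.9$, the sample $y$ just described has $w(\mathrm{Far}(y))\le0.1+\alpha^2/16<\alpha/4$. So Step 3 always applies, and less than half of the weight that it removes comes from $G$. ∎

**Proof of Lemma 14.** Scan the coordinates in decreasing order of $|\nu_e|$. Accept $e$ if every site that it touches is touched by fewer than $2\Delta$ accepted coordinates. Let $K$ be the accepted set, and let $\hat\nu=\nu_K$ be the restriction of $\nu$ to $K$. Let $K^*$ be the support of $\mu$.

The vector $c=(\nu-\mu)_{K\cup K^*}$ has degree at most $3\Delta$. Hence $\|c\|_*^2\le3\Delta(k+1)\|c\|_2^2$. Since $\|c\|_2^2=\langle c,\nu-\mu\rangle\le\beta\|c\|_*$, we get $\|c\|_2=O(\beta)$.

Each $e\in K^*\setminus K$ was rejected at some site $u$ that was already touched by $2\Delta$ accepted coordinates. At least $\Delta$ of these lie outside $K^*$, so
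$$\nu_e^2\le\frac1\Delta\sum_{e'\in K\setminus K^*,\ e'\ni u}\nu_{e'}^2 .$$
At most $\Delta$ members of $K^*$ touch $u$, and each $e'$ touches at most $k+1$ sites. Summing gives
$$\|\nu_{K^*\setminus K}\|_2^2\le(k+1)\|\nu_{K\setminus K^*}\|_2^2\le(k+1)\|c\|_2^2 .$$
Therefore $\|\hat\nu-\mu\|_2\le\|c\|_2+\|\nu_{K^*\setminus K}\|_2=O(\beta)$. ∎

**Proof of Lemma 15.** Write $H=H_h$. Note that $\ell_g(q)\le2\delta$ and $\|g\|_2^2\le\sum_q\ell_g(q)^2\le4L$.

*Overlapping pairs.* Consider an operator $Y=\sum y_{PQ}PQ$, where the sum is over pairs with overlapping supports and $|y_{PQ}|\le2|g_P||h_Q|$. The terms that act on a qubit $q$ have total norm $O(\delta(\ell_g(q)+\ell_h(q)))$. So $\mathrm{Inf}(Y)=O(\delta^2L)$, and Lemma 7 gives
$$\|Y-\Pi_0Y\|_2=O(\delta\sqrt L).\tag{4}$$

*The derivative.* By Duhamel's formula, the derivative equals
$$i\int_0^1e^{iuH}H_g\,e^{-iuH}\,du\cdot V .$$
It differs from $iH_gV$ by at most $\|[H,H_g]\|_2$. This commutator is traceless and has the form above, so its norm is $O(\delta\sqrt L)$ by (4).

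*The creation operator.* Fix $P$, and let $S=\operatorname{supp}P$. For a Pauli string $\sigma$ supported in $S$, Lemma 8(2) gives
$$V-\sigma V\sigma=(I-\sigma V\sigma V^\dagger)V=\big(i(H-\sigma H\sigma)+O(\delta\,\ell_h(S))\big)V,$$
where the error is in operator norm. Average over $\sigma$, multiply on the left by $g_PP$, and sum over $P$. Since $H-\mathbb E_SH$ consists of the terms of $H$ that meet $S$, we obtain
$$H_gV-a_gV=(iY+R)V,\qquad Y=\sum_{P,Q\text{ overlapping}}g_Ph_Q\,PQ,$$
where
$$\|R\|=O(\delta)\sum_q\ell_g(q)\,\ell_h(q)=O(\delta L).$$
We have $\Pi_0Y=\langle g,h\rangle I$. So (4) yields
$$\|H_gV-a_gV-i\langle g,h\rangle V\|_2=O(\delta L).\tag{5}$$
Together with the estimate on the derivative, this proves the first claim.

*High weights.* By Lemma 8(1),
$$\|[H_gV,\sigma_q]\|_2\le\|[H_g,\sigma_q]\|+\|H_g\|_2\,\|[V,\sigma_q]\|\le2\ell_g(q)+2\|g\|_2\,\ell_h(q).$$
Hence $\mathrm{Inf}(H_gV)=O(L^2)$. Also $\mathrm{Inf}(V)\le4L$ and $|\langle g,h\rangle|\le2L$. The second claim follows from (5) and Lemma 7. ∎

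## C Proof of Proposition 6

For $x\in\{\pm1\}^n$, let $U_x=\exp\big(\frac{i\pi}{2n}\sum_jx_jZ_j\big)\in\mathcal U_1$. It is diagonal, with phase $\frac\pi{2n}\langle x,z\rangle$ on the basis state $z\in\{\pm1\}^n$. Let $t=n/(2\pi\gamma)$. Obtain $V_x$ from $U_x$ by setting the phase to zero whenever $|\langle x,z\rangle|\le t$. Then
$$d_\diamond(U_x,V_x)\le\|U_x-V_x\|\le\frac1{4\gamma}.$$
On the other hand, $V_x$ has eigenvalues $\pm i$ at $z=\pm x$, so $d_\diamond(V_x,I)=1$.

A correct output is within $0.1$ of $I$ on input $I$, and within $0.35$ of $V_x$ on input $V_x$. These outcomes are disjoint, so the algorithm distinguishes $I$ from every $V_x$ with advantage $1/3$.

We use the hybrid argument of [BBBV97]. Fix a basis state $z$ and let $x$ be uniform. By Hoeffding's inequality, $V_x$ acts nontrivially on $z$ with probability at most $2e^{-t^2/(2n)}$. So for any fixed unit vector, including a workspace, applying $V_x$ moves it by at most $2\sqrt2\,e^{-t^2/(4n)}$ in expectation.

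Apply this to the states of the purified algorithm running on input $I$. After $T$ queries, the final states on inputs $I$ and $V_x$ have expected distance at most $2\sqrt2\,T\,e^{-n/(16\pi^2\gamma^2)}$. This must be at least $1/3$, which gives $T\ge\frac19e^{n/(160\gamma^2)}$. ∎
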